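\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\wt}{\widetilde}

\title{The Hodge index theorem for matroids on arbitrary varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bergman class of any matroid, pulled back to any irreducible projective variety mapping to the permutohedral variety, satisfies the Hodge index theorem with respect to all nef divisors on that variety. More generally, we characterize the Minkowski weights with this property on every smooth projective toric variety by a finite criterion. As an application, we prove the conjecture of Berget, Spink and Tseng on log-concavity for Schubert classes in the Chow ring of a matroid, with Schubert varieties replaced by arbitrary irreducible subvarieties of the flag variety.
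\end{abstract}

\maketitle

\section{Introduction}

Log-concavity theorems for matroids have drawn on two sources of inequalities.
\begin{enumerate}
\item The Hodge index theorem on an irreducible projective variety, as in the work of Huh and Katz \cite{HK12}. Any variety and any nef divisors may be used, but the matroid has to be realizable.
\item The Hodge--Riemann relations of Adiprasito, Huh and Katz \cite{AHK18} and their extensions \cite{ADH23,BEST23}. Any matroid may be used, but the divisors come from piecewise linear functions on a fan.
\end{enumerate}
In this paper we remove both restrictions at once.

Our starting point is a problem of Berget, Spink and Tseng \cite{BST23}. Let $M$ be a loopless matroid of rank $r+1$ on $\{0,\ldots,n\}$, let $X_n$ be the $n$-dimensional permutohedral variety, and let $[\Delta_M]\in A^{n-r}(X_n)$ be the Bergman class of $M$. They proved log-concavity of matroid $h$-vectors by intersecting $[\Delta_M]$ with products of nef divisors. They then observed that these products include certain Schubert classes. Here $X_n$ is embedded in the flag variety $\Fl_{n+1}$ as a general torus orbit closure, by a map $\iota$, and $[P_\sigma]\in A^{\ell(\sigma)}(X_n)$ denotes the pullback of the Schubert class indexed by $\sigma\in S_{n+1}$, studied by Klyachko \cite{K85}.

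\begin{conj}[{\cite[Section 12]{BST23}}]\label{conj:BST}
If $\ell(\sigma)=r-2$ and $H,K$ are the divisors of generalized permutohedra, then
\[
\deg([\Delta_M][P_\sigma]HK)^2\ \ge\ \deg([\Delta_M][P_\sigma]H^2)\,\deg([\Delta_M][P_\sigma]K^2).
\]
\end{conj}

They verified this for two families of permutations for which $[P_\sigma]$ factors into nef divisors. In general the conjecture mixes a class whose positivity is combinatorial with a class whose positivity is geometric. Our main result handles such mixtures on any variety. We work over an arbitrary algebraically closed field.

\begin{thm}\label{thm:main}
Let $M$ be any loopless matroid of rank $r+1$ on $\{0,\ldots,n\}$. Let $Y$ be any irreducible projective variety of dimension $n-r+d$, and let $f:Y\to X_n$ be any morphism. Write
\[
\langle D_1\cdots D_d\rangle=\deg\big(D_1\cdots D_d\cdot f^*[\Delta_M]\cap[Y]\big).
\]
Then for all nef $\R$-divisors $D_1,\ldots,D_d$ on $Y$ we have $\langle D_1\cdots D_d\rangle\ge 0$, and if $d\ge2$,
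\[
\langle D_1D_2D_3\cdots D_d\rangle^2\ \ge\ \langle D_1^2D_3\cdots D_d\rangle\,\langle D_2^2D_3\cdots D_d\rangle .
\]
\end{thm}

Some comments on the statement are in order.
\begin{enumerate}
\item For $Y=X_n$ it is the inequality of \cite{AHK18} for generalized permutohedra. Those divisors correspond to linear systems spanned by monomials. By resolving base loci, Theorem~\ref{thm:main} allows arbitrary linear systems on arbitrary irreducible subvarieties of the torus.
\item If $M$ is realizable, then $[\Delta_M]$ is the class of a wonderful compactification, and one can intersect $Y$ with a general translate of it. If $M$ is not realizable, no irreducible subvariety has class $[\Delta_M]$ \cite{H14}. The theorem says that the Hodge index inequalities produced by such a Bertini argument hold anyway.
\item The Bergman classes of several matroids, pulled back along several morphisms, may be multiplied together; see Theorem~\ref{thm:toric}.
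\item The theorem concerns the Hodge--Riemann relations in degrees zero and one. We make no claim in higher degrees.
\end{enumerate}

Taking $Y$ to be a suitable incidence variety, we obtain the following.

\begin{thm}\label{thm:schubert}
Let $Z_1,\ldots,Z_k\subset\Fl_{n+1}$ be irreducible subvarieties whose codimensions sum to $r-2$, and put $\Omega=[\Delta_M]\cdot\iota^*[Z_1]\cdots\iota^*[Z_k]$. Then for all nef divisors $H,K$ on $X_n$,
\[
\deg(\Omega\cdot HK)^2\ \ge\ \deg(\Omega\cdot H^2)\,\deg(\Omega\cdot K^2).
\]
In particular, Conjecture~\ref{conj:BST} holds for every matroid and every permutation.
\end{thm}

\subsection{Lorentzian classes on toric varieties}
It is natural to ask exactly which classes can replace $[\Delta_M]$ in Theorem~\ref{thm:main}. We give them a name. Chow rings have real coefficients, and $N^1(Y)$ is the space of $\R$-Cartier divisors modulo numerical equivalence.

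\begin{defn}\label{def:lor}
Let $X$ be a smooth projective variety. A class $z\in A^c(X)$ is \emph{Lorentzian} if for every $d\ge0$ and every morphism $f:Y\to X$ from an irreducible projective variety of dimension $c+d$, the numbers
\[
\langle D_1\cdots D_d\rangle_Y=\deg\big(D_1\cdots D_d\cdot f^*z\cap[Y]\big)
\]
have the following properties.
\begin{itemize}
\item[(P)] They are nonnegative when $D_1,\ldots,D_d$ are nef.
\item[(H)] If $d\ge2$ and $D_3,\ldots,D_d$ are nef, then the form $(x,y)\mapsto\langle xyD_3\cdots D_d\rangle_Y$ on $N^1(Y)$ has at most one positive eigenvalue.
\end{itemize}
\end{defn}

The definition quantifies over all varieties. On a toric variety, where Chow classes are Minkowski weights \cite{FS97}, we reduce it to a finite check. We call a class \emph{locally Lorentzian} if its weights are nonnegative, the positive-dimensional links in its support are connected, and the intersection form of each two-dimensional star has at most one positive eigenvalue. The precise statement is Definition~\ref{def:local}.

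\begin{thm}\label{thm:toric}
Let $X$ be a smooth projective toric variety and let $\Phi\in A^c(X)$. The following are equivalent.
\begin{enumerate}
\item $\Phi$ is locally Lorentzian with respect to the toric boundary.
\item $\Phi$ is Lorentzian.
\item For every morphism $g:X'\to X$ from a smooth projective variety and every Lorentzian class $z$ on $X'$, the class $z\cdot g^*\Phi$ is Lorentzian.
\end{enumerate}
\end{thm}

Condition (1) is Ross's characterization of Lorentzian fans \cite{R23}. Ross, and independently Br\"and\'en and Leake \cite{BL23}, showed that it implies the Alexandrov--Fenchel inequalities for convex piecewise linear functions on the fan, building on \cite{BH20,BES24}. It can fail for nonnegative weights, by an example of Babaee and Huh \cite{BaH17}. The new content of Theorem~\ref{thm:toric} is the passage from the fan to all varieties mapping to $X$. When $X$ is a product of projective spaces, this passage is provided by the theory of dually Lorentzian polynomials of Ross, S\"u\ss\ and Wannerer \cite{RSW23}.

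A related recent line of work concerns vector bundles. Larson and Partida \cite{LP26} prove the Hodge--Riemann relations for combinatorial projective bundles, and Larson and Stapledon \cite{LS26} and Li \cite{L26} obtain positivity theorems for Schur and Schubert classes, including those of the tautological classes of matroids. Our argument uses no bundle structure, which is why it applies to an arbitrary variety $Y$ and to arbitrary subvarieties $Z_i$. We do not claim that it recovers their results.

The proof takes place on $Y\times X$, where the variety and the Minkowski weight occupy different factors. We give $Y$ a normal crossings boundary with so many components that its strata behave like those of a projective toric variety. The local condition then makes sense on $Y\times X$, and it survives blowing up strata. After enough blow-ups, the graph of $Y\to X$ is cut out by nef divisors supported on the boundary, and a local-to-global argument finishes the proof.

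\subsection*{Organization}
Section~\ref{sec:forms} fixes conventions. Section~\ref{sec:boundaries} introduces polarized boundaries, and Section~\ref{sec:local} proves the local-to-global principle for them. Section~\ref{sec:operations} treats products and blow-ups. We prove Theorem~\ref{thm:toric} in Section~\ref{sec:graph} and Theorem~\ref{thm:main} in Section~\ref{sec:bergman}. Section~\ref{sec:flag} contains the proof of Theorem~\ref{thm:schubert} and a consequence for the reliability polynomial.

\section{Degrees and quadratic forms}\label{sec:forms}

From now on varieties are irreducible and projective unless they are explicitly open subsets. Our reference for intersection theory is \cite{F98}. We use the notation $\langle\,\cdot\,\rangle_Y$ of Definition~\ref{def:lor} whenever the class $z$ and the map from $Y$ are understood, and we often omit pullbacks of divisors from the notation. By the projection formula, passing to a generically finite cover of $Y$ of degree $e$ multiplies these numbers by $e$.

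Call a real symmetric bilinear form \emph{hyperbolic} if it has at most one positive eigenvalue.

\begin{lem}\label{lem:forms}
\begin{enumerate}
\item Hyperbolicity is preserved by limits, by nonnegative scaling, by pullback along linear maps, and by adding a negative semidefinite form.
\item A form that vanishes on a hyperplane is hyperbolic.
\item If $Q$ is hyperbolic and $Q(a,a)\ge0$, then $Q(x,a)^2\ge Q(x,x)Q(a,a)$ for all $x$.
\end{enumerate}
\end{lem}

\begin{proof}
A form is hyperbolic exactly when there is no plane on which it is positive definite. This gives (1) and (2). If the inequality in (3) failed, $x$ and $a$ would span such a plane.
\end{proof}

In particular, a Lorentzian class satisfies the inequalities of Theorem~\ref{thm:main}, and it is enough to verify (P) and (H) for ample $D_i$. The pullback of a Lorentzian class along a morphism of smooth varieties is Lorentzian, directly from the definition.

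Our geometric input is the classical Hodge index theorem, in the following form. See \cite[Section 1.6]{L04}; it is valid in every characteristic.

\begin{thm}\label{thm:hodge}
On every smooth variety, the class $1\in A^0$ is Lorentzian.
\end{thm}

\section{Polarized boundaries}\label{sec:boundaries}

In this section we describe the substitute for a projective fan that we will use on a general variety.

Let $X$ be a smooth variety. A \emph{boundary} on $X$ is a finite set $\cD$ of smooth prime divisors with simple normal crossings. Its \emph{strata} are $X$ and the connected components of the intersections of members of $\cD$. They are smooth varieties. A \emph{facet} of a stratum $Z$ is a stratum of codimension one in $Z$. Every stratum properly contained in $Z$ lies in a facet. If $D\in\cD$ does not contain $Z$, then $D|_Z$ is a sum of disjoint facets of $Z$. Two distinct facets of $Z$ meet transversally, in the disjoint union of their common facets.

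Write $V(Z)\subset N^1(Z)$ for the span of the facets of $Z$. Thus $V(X)$ is spanned by $\cD$.

\begin{defn}
Let $\cN\subset V(X)$ be the convex cone of classes $A$ such that, for every stratum $Z$, the restriction $A|_Z\in N^1(Z)$ is a nonnegative combination of facets of $Z$. The boundary is \emph{polarized} if $\cN$ spans $V(X)$. In that case we write $\cK$ for the interior of $\cN$ in $V(X)$, which is dense in $\cN$.
\end{defn}

The toric boundary of a smooth projective toric variety is polarized. Indeed, its strata are toric varieties, and every nef class on a toric variety is represented by an effective invariant divisor.

\begin{lem}\label{lem:basic}
Suppose the boundary is polarized, and let $Z$ be a stratum.
\begin{enumerate}
\item Every class in $\cN$ is nef.
\item If $A\in\cK$, then $A|_Z=\sum_F a_FF$, where $F$ runs over all facets of $Z$ and every $a_F$ is positive.
\item For each facet $F$ of $Z$, restriction maps $V(Z)$ into $V(F)$.
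\end{enumerate}
\end{lem}

\begin{proof}
(1) Given an irreducible curve, take a minimal stratum containing it. The curve lies in no facet of this stratum, so it meets each facet nonnegatively.

(2) Let $B$ be the sum of the members of $\cD$ not containing $Z$. Then $B|_Z$ is the sum of all facets of $Z$, and $A-\epsilon B\in\cN$ for small $\epsilon>0$.

(3) A facet of $Z$ other than $F$ restricts to a sum of facets of $F$. The facet $F$ is a connected component of $Z\cap D$ for some $D\in\cD$, so $F|_F=D|_F$. This lies in $V(F)$ because $D$ is a difference of two elements of $\cN$.
\end{proof}

\begin{lem}\label{lem:exist}
Let $Y$ be a smooth variety with a boundary $\cD_0$, and let $D_1,\ldots,D_m\in N^1(Y)$ be ample. Then $\cD_0$ is contained in a polarized boundary for which $V(Y)=N^1(Y)$ and $D_1,\ldots,D_m\in\cN$.
\end{lem}

\begin{proof}
Choose very ample divisors $H_1,\ldots,H_s$ that span $N^1(Y)$ and generate a cone containing every $D_i$. For each $j$, add to $\cD_0$ the components of $\dim Y+1$ general members of $|H_j|$. Bertini's theorem, applied to all strata at each step, shows that the result is a boundary. A stratum lies in at most $\dim Y$ boundary divisors. So one of the chosen members of $|H_j|$ does not contain it, and restricts to a sum of its facets. Hence $H_j\in\cN$ for all $j$.
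\end{proof}

\section{Locally Lorentzian classes}\label{sec:local}

Throughout this section $X$ is a smooth variety with a polarized boundary, and $z\in A^c(X)$. For a stratum $Z$ put $d(Z)=\dim Z-c$. If $d(Z)=0$, the \emph{weight} of $Z$ is $w(Z)=\deg(z\cap[Z])$. We call a stratum \emph{live} if it contains a $c$-dimensional stratum of nonzero weight. In the toric case $w$ is the Minkowski weight of $z$, and the live strata correspond to the cones in its support.

For a live stratum $Z$, let $G(Z)$ be the graph whose vertices are the live facets of $Z$, two of them being adjacent if they have a live facet in common. If $d(Z)\ge1$ this graph is nonempty.

\begin{defn}\label{def:local}
The class $z$ is \emph{locally Lorentzian} with respect to the boundary if
\begin{itemize}
\item[(a)] all weights are nonnegative;
\item[(b)] $G(Z)$ is connected for every live stratum $Z$ with $d(Z)\ge2$;
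\item[(c)] the form $\langle xy\rangle_Z$ on $V(Z)$ is hyperbolic for every live stratum $Z$ with $d(Z)=2$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:positive}
Let $Z$ be a stratum with $d=d(Z)\ge0$.
\begin{enumerate}
\item If $Z$ is not live, then $\langle x_1\cdots x_d\rangle_Z=0$ for all $x_i\in V(Z)$.
\item If $Z$ is live and \textup{(a)} holds, then $\langle A_1\cdots A_d\rangle_Z>0$ for all $A_i\in\cK$.
\end{enumerate}
\end{lem}

\begin{proof}
Both statements are clear for $d=0$. For $d>0$, expand the first factor into facets and apply induction, using parts (3) and (2) of Lemma~\ref{lem:basic} respectively.
\end{proof}

The next two propositions use the following setup. Assume (a). Let $Z$ be live with $d=d(Z)\ge2$, let $A,A_3,\ldots,A_d\in\cK$, and consider the form
\[
Q(x,y)=\langle xyA_3\cdots A_d\rangle_Z\qquad\text{on }V(Z).
\]
The facets that are not live lie in the kernel of $Q$, by Lemma~\ref{lem:positive}(1). Let $F_1,\ldots,F_m$ be the live facets and put $q_{ij}=Q(F_i,F_j)$. Then $Q$ is hyperbolic if and only if the matrix $q$ is.

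For $i\ne j$, the entry $q_{ij}$ is the sum of $\langle A_3\cdots A_d\rangle_C$ over the common facets $C$ of $F_i$ and $F_j$. So it is nonnegative, and it is positive exactly when $F_i$ and $F_j$ are adjacent in $G(Z)$. Finally, let $a_i>0$ be the coefficient of $F_i$ in an expression for $A|_Z$ as in Lemma~\ref{lem:basic}(2). Then
\begin{equation}\label{eq:b}
b_i:=(qa)_i=\langle AA_3\cdots A_d\rangle_{F_i}>0 .
\end{equation}

\begin{prop}\label{prop:globallocal}
A Lorentzian class is locally Lorentzian with respect to every polarized boundary.
\end{prop}

\begin{proof}
Conditions (a) and (c) are special cases of (P) and (H). For (b), use the setup above. The matrix $q$ is hyperbolic by (H) and Lemma~\ref{lem:basic}(1). Suppose $G(Z)$ is disconnected, and write $a=a'+a''$ according to a partition of its vertices into two nonempty sets with no edge between them. Then $a'$ and $a''$ are orthogonal for $q$, and both have positive square by \eqref{eq:b}. This is a contradiction.
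\end{proof}

The converse direction is the Bochner argument of Shenfeld and van Handel \cite{SvH19}, which goes back to Alexandrov and is used for fans in \cite{BL23,R23}.

\begin{prop}\label{prop:localglobal}
Suppose $z$ is locally Lorentzian. Let $Z$ be a stratum with $d=d(Z)\ge0$, and let $A_1,\ldots,A_d\in\cN$. Then $\langle A_1\cdots A_d\rangle_Z\ge0$. If $d\ge2$, the form $\langle xyA_3\cdots A_d\rangle_Z$ on $V(Z)$ is hyperbolic.
\end{prop}

\begin{proof}
By continuity we may assume that all $A_i$ lie in $\cK$. Lemma~\ref{lem:positive} gives the first claim, and lets us assume that $Z$ is live in the second. We induct on $d$. The case $d=2$ is (c).

Let $d\ge3$, and use the setup above with $A=A_3$. Identify $x\in\R^m$ with $\sum x_iF_i\in V(Z)$. Define an inner product and an operator on $\R^m$ by
\[
(x,y)=\sum_i\frac{b_i}{a_i}x_iy_i,\qquad (Tx)_i=\frac{a_i}{b_i}(qx)_i .
\]
Then $(x,Ty)=Q(x,y)$, so $T$ is self-adjoint, and $Ta=a$. The off-diagonal entries of $T$ are nonnegative, and $T$ is irreducible by (b). Applying the Perron--Frobenius theorem to $T+\lambda I$ for large $\lambda$, we see that $1$ is the largest eigenvalue of $T$ and that it is simple.

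The class $x$ restricts into $V(F_i)$ by Lemma~\ref{lem:basic}(3). The induction hypothesis on $F_i$ and Lemma~\ref{lem:forms}(3) therefore give
\[
(qx)_i^2=\langle xA_3A_4\cdots A_d\rangle_{F_i}^2\ \ge\ b_i\,\langle x^2A_4\cdots A_d\rangle_{F_i}.
\]
Multiply by $a_i/b_i$ and sum over $i$. Since the facets that are not live contribute zero, we obtain
\[
(Tx,Tx)\ \ge\ \sum_i a_i\langle x^2A_4\cdots A_d\rangle_{F_i}=\langle x^2A_3A_4\cdots A_d\rangle_Z=(x,Tx).
\]
So $T$ has no eigenvalue in the interval $(0,1)$. Hence $1$ is its only positive eigenvalue, and $Q$ is hyperbolic.
\end{proof}

\section{Products and blow-ups}\label{sec:operations}

We now show that the local condition is stable under two operations. For fans these are products and edge subdivisions, and the corresponding statements appear in \cite{ADH23,BL23,R23}.

\begin{prop}\label{prop:product}
For $i=1,2$, let $z_i\in A^{c_i}(X_i)$ be locally Lorentzian with respect to a polarized boundary on a smooth variety $X_i$. The preimages of the two boundaries form a polarized boundary on $X_1\times X_2$, whose cone $\cN$ contains the pullbacks of the cones of both factors. The class $z_1\times z_2$ is locally Lorentzian with respect to it.
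\end{prop}

\begin{proof}
The strata are the products $Z=Z_1\times Z_2$ of strata, and $V(Z)=V(Z_1)\oplus V(Z_2)$. The claims about the boundary follow.

A stratum of dimension $c_1+c_2$ has weight $w(Z_1)w(Z_2)$ if $\dim Z_i=c_i$ for both $i$, and has weight zero otherwise. This proves (a), and shows that $Z$ is live exactly when $Z_1$ and $Z_2$ are.

Let $Z$ be live with $d(Z)=d(Z_1)+d(Z_2)\ge2$. Suppose first that $d(Z_2)=0$. Then $G(Z)=G(Z_1)$, and degrees on $Z$ are $w(Z_2)$ times the degrees of the $V(Z_1)$-components on $Z_1$. So (b) and (c) are inherited from $Z_1$. The case $d(Z_1)=0$ is symmetric.

Otherwise each $Z_i$ has a live facet. For any live facets $F_1$ and $F_2$, the vertices $F_1\times Z_2$ and $Z_1\times F_2$ are adjacent, so $G(Z)$ is connected. If moreover $d(Z)=2$, then
\[
\langle(x_1+x_2)^2\rangle_Z=2\langle x_1\rangle_{Z_1}\langle x_2\rangle_{Z_2}\qquad(x_i\in V(Z_i)),
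\]
which is hyperbolic by Lemma~\ref{lem:forms}(2).
\end{proof}

Next let $X$ be a smooth variety with a boundary, let $C$ be a stratum of codimension two, and let $B_1,B_2$ be the boundary divisors containing $C$. Let $\pi:\wt X\to X$ be the blow-up of $C$. The exceptional divisor $E$ and the strict transforms of the boundary divisors form a boundary on $\wt X$.

The divisor $E$ is a $\PP^1$-bundle over $C$. On it, $\wt B_1$ and $\wt B_2$ cut out disjoint sections, and the remaining boundary divisors cut out preimages of facets of $C$. The strata of $\wt X$ not contained in $E$ are strict transforms. Consequently every stratum $W$ of $\wt X$ maps onto a stratum $Z$ of $X$, in one of three ways.
\begin{itemize}
\item[(I)] The map $W\to Z$ is an isomorphism that matches the strata of $W$ with those of $Z$. This covers the strict transform of a stratum $Z\not\subset C$ lying in $B_1$ or $B_2$, and the sections $\pi^{-1}(Z)\cap\wt B_i$ over a stratum $Z\subset C$.
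\item[(II)] The stratum $Z$ lies in $C$, and $W=\pi^{-1}(Z)$ is a $\PP^1$-bundle. The facets of $W$ are the two sections and the preimages of the facets of $Z$.
\item[(III)] The stratum $Z$ lies in neither $B_1$ nor $B_2$. Then $Z\cap C$ is a disjoint union of strata $C_1,\ldots,C_s$ of codimension two in $Z$, with $s\ge0$, and $W=\pi^{-1}(Z)$ is the blow-up of $Z$ along them. The facets of $W$ are the divisors $E_k=\pi^{-1}(C_k)$ and the strict transforms of the facets of $Z$.
\end{itemize}

\begin{prop}\label{prop:blowup}
If the boundary of $X$ is polarized, then so is the boundary of $\wt X$, and its cone $\wt\cN$ contains $\pi^*\cN$. If in addition $z$ is locally Lorentzian, then so is $\pi^*z$.
\end{prop}

\begin{proof}
In each of the three cases, a facet of $Z$ pulls back to a sum of facets of $W$. Hence $\pi^*\cN\subset\wt\cN$.

Take $A\in\cK$ and $\epsilon>0$ such that $A-\epsilon B_1$ and $A-\epsilon B_2$ lie in $\cN$. We claim that $\pi^*A-\epsilon E\in\wt\cN$. On a stratum disjoint from $E$, this class agrees with $\pi^*A$. A stratum meeting $E$ is not contained in both $\wt B_1$ and $\wt B_2$. If it is not contained in $\wt B_i$, then
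\[
\pi^*A-\epsilon E=\pi^*(A-\epsilon B_i)+\epsilon\wt B_i
\]
restricts to a nonnegative combination of its facets. This proves the claim. As $V(\wt X)=\pi^*V(X)+\R E$, the new boundary is polarized.

Now suppose that $z\in A^c(X)$ is locally Lorentzian. By the projection formula, a $c$-dimensional stratum $W$ has weight $w(Z)$ in cases (I) and (III), and weight zero in case (II). This proves (a). In every case, each stratum of $Z$ is the birational image of a stratum of $W$, namely a strict transform or a section. It follows that $W$ is live if and only if $Z$ is live.

It remains to check (b) and (c) for a live stratum $W$ with $d(W)\ge2$. In case (I) they are inherited from $Z$.

In case (II) we have $d(Z)=d(W)-1\ge1$, so $Z$ has a live facet. Both sections are adjacent to the preimage of every live facet of $Z$, so $G(W)$ is connected. If $d(W)=2$, the form $\langle xy\rangle_W$ vanishes on the hyperplane $\pi^*N^1(Z)\subset N^1(W)$ by the projection formula. So it is hyperbolic.

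In case (III) we have $d(Z)=d(W)$. Suppose two facets $F,F'$ of $Z$ have a live common facet $C'$. If $C'$ is not among the $C_k$, then its strict transform is a live common facet of $\wt F$ and $\wt F'$. If $C'=C_k$, then each of $\wt F$ and $\wt F'$ meets $E_k$ in a section over $C_k$, so both are adjacent to $E_k$. Every live $E_k$ occurs in this way. Since $G(Z)$ is connected, so is $G(W)$.

Finally, let $d(W)=2$ in case (III). We have $V(W)=\pi^*V(Z)+\sum_k\R E_k$. The $E_k$ are disjoint, with $\pi_*E_k=0$ and $\pi_*(E_k^2)=-[C_k]$. Therefore
\[
\Big\langle\big(\pi^*x+\textstyle\sum_k t_kE_k\big)^2\Big\rangle_W=\langle x^2\rangle_Z-\sum_k w(C_k)\,t_k^2 .
\]
This is hyperbolic by (a) and (c) for $z$ and Lemma~\ref{lem:forms}(1).
\end{proof}

\section{Graphs as complete intersections}\label{sec:graph}

In this section we prove Theorem~\ref{thm:toric}. We cut out the graph of a map to a toric variety by the ratios of corresponding torus coordinates. This is modeled on the treatment of the diagonal in tropical intersection theory by Allermann and Rau \cite{AR10}. To turn these ratios into morphisms we use the following lemma, which is a case of Goward's algorithm \cite{G05}.

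\begin{lem}\label{lem:separate}
Let $u$ be a nonzero rational function on a smooth variety, with divisor supported on a boundary. After finitely many blow-ups of codimension two strata, the divisor of zeros and the divisor of poles of $u$ are disjoint.
\end{lem}

\begin{proof}
Call a codimension two stratum \emph{bad} if $u$ has orders $a>0$ and $-b<0$ along the two boundary divisors containing it. Its \emph{type} is $(\max(a,b),\min(a,b))$. We must remove all bad strata.

Blow up a bad stratum $C\subset B_1\cap B_2$ of lexicographically largest type. Replacing $u$ by $1/u$ if necessary, we may assume that its orders along $B_1,B_2$ are $a,-b$ with $a\ge b>0$. Then $u$ has order $a-b\ge0$ along $E$. The codimension two strata of the blow-up are the facets of $E$ and the strict transforms of the old ones other than $C$. The latter keep their orders.

Suppose a facet of $E$ is bad. Then $a>b$, and the facet lies on the strict transform of a boundary divisor $B$ that meets $C$ and along which $u$ has order $-b'<0$. Since $B$ meets $B_1$, the choice of $C$ forces $b'\le b$. Thus $\max(a-b,b')<a$, and the facet has smaller type than $C$.

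So the number of bad strata of the largest type drops by one, and no larger type appears. The process therefore terminates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
The implication (2)$\Rightarrow$(1) is Proposition~\ref{prop:globallocal}. For (3)$\Rightarrow$(2), take $g$ to be the identity and $z=1$, and use Theorem~\ref{thm:hodge}.

Assume (1), and let $z\in A^{c'}(X')$ be Lorentzian. Let $Y\to X'$ be a morphism from a variety of dimension $c+c'+d$, and let $f:Y\to X$ be its composite with $g$. Let $D_1,\ldots,D_d$ be nef classes on $Y$. We must verify (P) and (H) for $z\cdot f^*\Phi$.

\smallskip\noindent\emph{Step 1: Reductions.}
Replace $X$ by the smallest torus orbit closure containing $f(Y)$, and $\Phi$ by its restriction. Conditions (a), (b), (c) pass to this restriction. Now $f(Y)$ meets the open torus $T\subset X$. Let $m=\dim X$.

By de Jong's theorem \cite[Theorem 4.1]{dJ96}, there is a generically finite cover of $Y$ by a smooth projective variety on which the preimage of $X\setminus T$ is supported on a simple normal crossings divisor. Replace $Y$ by this cover. After this replacement, we may assume by continuity that the $D_i$ are ample. By Lemma~\ref{lem:exist}, $Y$ has a polarized boundary containing $f^{-1}(X\setminus T)$, with $V(Y)=N^1(Y)$ and with every $D_i$ in $\cN$.

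The pullback of $z$ to $Y$ is Lorentzian, so it is locally Lorentzian by Proposition~\ref{prop:globallocal}. Hence $z\times\Phi$ is locally Lorentzian on $Y\times X$, by Proposition~\ref{prop:product}.

\smallskip\noindent\emph{Step 2: The divisors $h_i$.}
Let $\chi_1,\ldots,\chi_m$ be a basis of the characters of $T$, and consider the rational functions
\[
u_i(y,x)=\chi_i(x)/\chi_i(f(y))
\]
on $Y\times X$. Their divisors are supported on the boundary. Apply Lemma~\ref{lem:separate} to each in turn, noting that its conclusion persists under further blow-ups. We obtain a sequence of blow-ups of codimension two strata
\[
\pi:S\to Y\times X
\]
such that $u=(u_1,\ldots,u_m):S\to(\PP^1)^m$ is a morphism. By Proposition~\ref{prop:blowup}, the boundary of $S$ is polarized, the class $\pi^*(z\times\Phi)$ is locally Lorentzian, and the pullbacks of the $D_i$ lie in the cone $\cN_S$ of $S$. Also, $N^1(Y)=V(Y)$ pulls back into $V(S)$.

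Let $h_i\in N^1(S)$ be the class of a fiber of $u_i$. It is represented by the divisor of zeros of $u_i$ and also by its divisor of poles. These are disjoint effective divisors supported on the boundary. For any stratum, one of the two has no component containing that stratum. Hence $h_i\in\cN_S$.

\smallskip\noindent\emph{Step 3: The product of the $h_i$ is the graph.}
Let $Y^\circ\subset Y$ be the complement of the boundary. The complement of the boundary of $S$ is $Y^\circ\times T$. Identify $T$ with the open torus of $(\PP^1)^m$ using the $\chi_i$. For $t\in T$, the fiber $u^{-1}(t)$ meets $Y^\circ\times T$ in the reduced graph of $y\mapsto t\cdot f(y)$.

Take $t$ general. Then $u^{-1}(t)$ has pure dimension $\dim Y$, and its cycle represents $h_1\cdots h_m$. Each boundary divisor of $S$ has dimension $\dim Y+m-1$, so it meets $u^{-1}(t)$ in dimension less than $\dim Y$. Thus no component of the fiber lies in the boundary, and
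\[
\pi_*(h_1\cdots h_m)=[\Gamma_{tf}],
\]
where $\Gamma_{tf}\subset Y\times X$ is the graph of $t\cdot f$.

The torus acts trivially on $A^\bullet(X)$, so $(tf)^*\Phi=f^*\Phi$. The projection formula now gives, for all $x_1,\ldots,x_d\in N^1(Y)$,
\begin{equation}\label{eq:graph}
\deg\big(x_1\cdots x_d\cdot z\cdot f^*\Phi\cap[Y]\big)=\langle x_1\cdots x_d\,h_1\cdots h_m\rangle_S ,
\end{equation}
where the right side is taken with respect to $\pi^*(z\times\Phi)$.

\smallskip\noindent\emph{Step 4: Conclusion.}
Apply Proposition~\ref{prop:localglobal} to the stratum $S$, for which $d(S)=d+m$. Since the $D_i$ and the $h_j$ lie in $\cN_S$, the right side of \eqref{eq:graph} is nonnegative when $x_i=D_i$ for all $i$. When $x_i=D_i$ for $i\ge3$, it is a hyperbolic form in $x_1,x_2$. These are (P) and (H).
\end{proof}

\section{Bergman classes}\label{sec:bergman}

To deduce Theorem~\ref{thm:main}, we need to know that Bergman classes are locally Lorentzian. This is contained in \cite{AHK18}, and is explicit in \cite{BES24,BL23,R23}. The verification is short, so we include it.

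The strata of $X_n$ are indexed by chains
\[
\cF:\quad\emptyset=F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_k\subsetneq F_{k+1}=\{0,\ldots,n\}.
\]
The stratum $Z_\cF$ has codimension $k$, and is the product of the permutohedral varieties of the sets $F_{i+1}\setminus F_i$. A Chow class on a smooth projective toric variety is determined by its weights \cite{FS97}. The class $[\Delta_M]$ gives weight $1$ to a chain with $k=r$ if it consists of flats of $M$, and weight $0$ otherwise.

\begin{prop}\label{prop:bergman}
The class $[\Delta_M]$ is locally Lorentzian with respect to the toric boundary of $X_n$.
\end{prop}

\begin{proof}
Condition (a) is clear. The stratum $Z_\cF$ is live exactly when $\cF$ is a chain of flats, and then $d(Z_\cF)=r-k$. Comparing weights shows that the restriction of $[\Delta_M]$ to such a stratum is the exterior product of the Bergman classes of the minors $M_i=(M|F_{i+1})/F_i$.

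Suppose $r-k\ge2$. The vertices of $G(Z_\cF)$ are the flats that can be inserted into $\cF$, and two are adjacent when they are comparable. If at least two of the $M_i$ have rank greater than one, the graph is connected, because flats in different intervals of $\cF$ are comparable. Otherwise all vertices lie in a single interval of rank at least three. Every vertex then contains an atom of that interval, and any two atoms lie in a common flat of relative rank two. This proves (b).

If $r-k=2$, there are two cases. If two of the minors have rank two, the quadratic form is a product of two linear forms, as in the proof of Proposition~\ref{prop:product}. Otherwise one minor $N$ has rank three and the others have rank one. The form is then pulled back from the degree one part of the Chow ring of $N$ \cite[Section 5]{AHK18}. That space is spanned by the classes $x_L$ of the rank two flats together with $\alpha=\sum_{F\ni e}x_F$, which does not depend on the element $e$. These classes are pairwise orthogonal, with $\deg(\alpha^2)=1$ and $\deg(x_L^2)=-1$. This proves (c).
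\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:bergman} and Theorem~\ref{thm:toric}, the class $[\Delta_M]$ is Lorentzian. Now apply Lemma~\ref{lem:forms}(3).
\end{proof}

\section{Schubert classes and the reliability polynomial}\label{sec:flag}

We now use the freedom to choose $Y$. The variety we need is the total space of the family of translates in Kleiman's transversality theorem \cite{K74}, which is in general far from toric.

\begin{prop}\label{prop:homogeneous}
Let $F$ be a product of partial flag varieties, let $g:X\to F$ be a morphism from a smooth variety, and let $z$ be a Lorentzian class on $X$.
\begin{enumerate}
\item For every irreducible subvariety $Z\subset F$, the class $z\cdot g^*[Z]$ is Lorentzian on $X$.
\item The class $g_*z$ is Lorentzian on $F$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $G$ be the product of projective linear groups that acts transitively on $F$. It is an open subset of a product $\PP$ of projective spaces of matrices. The class of a point of $\PP$ is a product $H_1\cdots H_N$ of nef divisors, where $N=\dim G$.

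Let $f:Y\to X$ be a morphism from a variety, and define
\[
\mu:Y\times G\to F,\qquad\mu(y,A)=A\cdot g(f(y)).
\]
The map $(y,A)\mapsto(y,\mu(y,A))$ is a Zariski locally trivial fibration over $Y\times F$ whose fiber is a parabolic subgroup. So $\mu$ is flat, and $\mu^{-1}(Z)$ is reduced and irreducible. Let $I\subset Y\times\PP$ be its closure, and let $p:I\to Y$ be the projection.

The class $p_*(H_1\cdots H_N\cap[I])$ is the Gysin restriction of $[I]$ to $Y\times\{1\}$. This restriction can be computed in the open set $Y\times G$. There $[I]$ equals $\mu^*[Z]\cap[Y\times G]$, because $\mu$ is flat \cite[Proposition 8.1.2]{F98}. Since $\mu$ agrees with $gf$ on $Y\times\{1\}$, we get
\[
p_*(H_1\cdots H_N\cap[I])=f^*g^*[Z]\cap[Y].
\]
Therefore, for $x_1,\ldots,x_d\in N^1(Y)$,
\[
\deg\big(x_1\cdots x_d\cdot f^*(z\cdot g^*[Z])\cap[Y]\big)
=\deg\big(x_1\cdots x_d\,H_1\cdots H_N\cdot(fp)^*z\cap[I]\big).
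\]
Properties (P) and (H) for $z\cdot g^*[Z]$ on $Y$ thus follow from the same properties for $z$ on $I$.

(2) The pullback of $z$ to $X\times F$ is Lorentzian. Apply (1) to the map $g\times\mathrm{id}:X\times F\to F\times F$ and the diagonal of $F\times F$. This shows that $z\cdot[\Gamma_g]$ is Lorentzian on $X\times F$, where $\Gamma_g$ is the graph of $g$. Given $Y\to F$, test this class on $X\times Y\to X\times F$. Its degrees against divisors pulled back from $Y$ are the degrees of $g_*z$ on $Y$, so (P) and (H) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schubert}]
The class $[\Delta_M]$ is Lorentzian. Applying Proposition~\ref{prop:homogeneous}(1) once for each $Z_i$ shows that $\Omega\in A^{n-2}(X_n)$ is Lorentzian. Take $Y=X_n$ and use Lemma~\ref{lem:forms}(3). Conjecture~\ref{conj:BST} is the case where $k=1$ and $Z_1$ is a Schubert variety, since Schubert varieties are irreducible and the divisors of generalized permutohedra are nef.
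\end{proof}

We finish with a consequence for the degrees $\deg([\Delta_M][P_\sigma])$ with $\ell(\sigma)=r$, taken all together. Let $\Omega_\sigma\subset\Fl_{n+1}$ be the $r$-dimensional Schubert variety dual to the Schubert class indexed by $\sigma$. Likewise, for a partition $\lambda$ of $r$ fitting in a $p\times(n+1-p)$ box, let $\Omega_\lambda\subset\Gr(p,n+1)$ be the $r$-dimensional Schubert variety dual to the Schubert class indexed by $\lambda$. Let $s_\lambda$ be the Schur polynomial, let $T_M$ be the Tutte polynomial, and let
\[
R_M(y)=(1-y)^{r+1}y^{n-r}T_M(1,y^{-1})
\]
be the reliability polynomial.

\begin{cor}
For every loopless matroid $M$ of rank $r+1$ on $\{0,\ldots,n\}$, the class
\[
\sum_{\ell(\sigma)=r}\deg([\Delta_M][P_\sigma])\,[\Omega_\sigma]
\]
is Lorentzian on $\Fl_{n+1}$. For $1\le p\le n$, the class
\[
\sum_\lambda\Big([y^p]\,R_M(y)\sum_{i\ge1}s_\lambda(1^i)\,y^i\Big)\,[\Omega_\lambda]
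\]
is Lorentzian on $\Gr(p,n+1)$.
\end{cor}

\begin{proof}
The first class is $\iota_*[\Delta_M]$. Berget, Spink and Tseng \cite[Section 12]{BST23} show that the coefficient of $[\Omega_\lambda]$ in the second class equals $\deg([\Delta_M][P_\sigma])$, where $\sigma$ is the $p$-Grassmannian permutation of $\lambda$. So the second class is the pushforward of $[\Delta_M]$ to $\Gr(p,n+1)$. Both statements now follow from Proposition~\ref{prop:homogeneous}(2).
\end{proof}

\end{document}
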